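\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Toda systems and Lawson's conjecture on the Ricci condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

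\begin{abstract}
We classify the minimal surfaces in spheres of any dimension that are locally isometric to a minimal surface in $S^3$. Lawson conjectured in 1971 that the non-flat ones are direct sums of members of an associated family. First, we show that every such surface solves a fourth order ordinary differential equation attached to a periodic Toda system, with a unitary matrix as its eigenvalue. Then, we construct counterexamples for every non-flat metric of finite type. Finally, we prove that there are no others. As a result, the conjecture is true in $S^n$ for $n\le 6$, false in $S^7$, and true in all dimensions for closed surfaces of negative Euler characteristic.
\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Ricci characterizes the metrics of minimal surfaces in $\R^3$ by a differential equation for the Gaussian curvature $K$. Calabi \cite{C} described the minimal surfaces in Euclidean spaces that have a given metric. Lawson \cite{L2} showed that a minimal surface in $\R^n$ satisfying Ricci's equation is a direct sum of at most two associate surfaces in $\R^3$. These results rest on the Weierstrass representation, which is not available in spheres.

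The metric $ds^2$ of a minimal surface in the unit sphere $S^3$ satisfies the \emph{spherical Ricci condition}
\begin{equation}\label{ricci}
\Delta\log(1-K)=4K\qquad\text{wherever }K<1.
\end{equation}
Throughout the paper, $(M,ds^2)$ is a connected, simply connected surface with $K<1$ which satisfies \eqref{ricci}. It need not be complete. Condition \eqref{ricci} says that $(1-K)^{1/2}ds^2$ is flat, so this metric equals $2|dz|^2$ for a local diffeomorphism $z:M\to\C$. Then
\begin{equation}\label{sinh}
ds^2=2e^w|dz|^2,\qquad 1-K=e^{-2w},\qquad w_{z\bar z}=e^{-w}-e^{w}.
\end{equation}
For each $\lambda$ with $|\lambda|=1$, there is an isometric minimal immersion $f_\lambda:M\to S^3$ with Hopf differential $\lambda\,dz^2$, unique up to $O(4)$ \cite{L1}. We fix this \emph{associated family}, with $f_{-\lambda}=f_\lambda$. If $\sum a_j^2=1$, then
\begin{equation}\label{lsum}
a_1f_{\lambda_1}\oplus\cdots\oplus a_mf_{\lambda_m}:M\to S^{4m-1}
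\end{equation}
is again isometric and minimal. We call two maps \emph{congruent} if they differ by a linear isometry between the spans of their images, and we call a map congruent to \eqref{lsum} a \emph{Lawson sum}. A map to $S^n$ is \emph{full} if its image spans $\R^{n+1}$.

\begin{conjecture}[Lawson \cite{L2}; see also \cite{V2}]\label{conj}
If $ds^2$ is not flat, then every isometric minimal immersion $M\to S^n$ is a Lawson sum.
\end{conjecture}

The flat minimal surfaces were classified by Kenmotsu \cite{Ke} and Bryant \cite{Br}. Special cases of the conjecture were proved by Naka \cite{N}, by Sakaki \cite{S} for $n=4$, and by Vlachos for compact surfaces with $n\le6$ \cite{V1} and for classes of surfaces whose higher Hopf differentials are all holomorphic \cite{V2}. Tsouri and Vlachos \cite{TV} record the general case as open, and we know of no later progress. In this paper we find all the immersions in question.

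Our approach has a parallel in the work of Lin, Nie and Wei \cite{LNW}. They study a solution of the $SU(n)$ Toda system through an ordinary differential operator which is a product of first order factors. They constrain it by holomorphic invariants, and they build solutions from positive Hermitian forms on its kernel that are invariant under the monodromy. Equation \eqref{sinh} is a Toda system of period four, and the corresponding product, with $\p=\p/\p z$, is
\begin{equation}\label{op}
\cL=(\p+w_z)\,\p\,(\p-w_z)\,\p .
\end{equation}
In our setting, the shift by one period of the Toda system takes the place of the monodromy. Our first result says that this shift is always unitary.

\begin{theorem}\label{necessary}
Let $f:M\to S^n$ be a full isometric minimal immersion. Then $\cL f=Uf$ for a constant unitary matrix $U$, and $f$ is congruent to
\begin{equation}\label{form}
H_1^{1/2}f_{\lambda_1}\oplus\cdots\oplus H_m^{1/2}f_{\lambda_m},
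\end{equation}
where the $\lambda_j^2$ are distinct and the $H_j$ are nonzero positive semidefinite real symmetric $4\times4$ matrices. The pairs $(\lambda_j^2,H_j)$ are determined by $f$, and $n+1=\sum_j\rank H_j$. In particular, $f$ is a Lawson sum if and only if all the $H_j$ are scalar.
\end{theorem}

To say which $H_j$ occur, we recall a notion from the theory of minimal tori. The equation for $w$ in \eqref{sinh} is the compatibility condition of the system
\begin{equation}\label{lax}
\varphi_z=A_\nu\varphi,\quad \varphi_{\bar z}=B_\nu\varphi,\qquad
A_\nu=\begin{pmatrix}\frac{w_z}2&1\\ \nu&-\frac{w_z}2\end{pmatrix},\quad
B_\nu=-\frac12\begin{pmatrix}0&\nu^{-1}e^{w}\\ e^{-w}&0\end{pmatrix},
\end{equation}
where $\nu\in\C^*$ and $\varphi=(\varphi_0,\varphi_1)^t$.

\begin{definition}[cf.\ \cite{PS,H,BFPP}]\label{ft}
The metric is of \emph{finite type} if there is a nonzero Laurent polynomial $\xi(\nu)$, whose coefficients are maps $M\to\sltwo(\C)$, such that $\xi_z=[A_\nu,\xi]$ and $\xi_{\bar z}=[B_\nu,\xi]$. After dividing by a scalar polynomial, we may assume that $\xi$ vanishes for no $\nu\in\C^*$. Then $\det\xi(\nu)$ is constant on $M$ and has an even number $2g$ of zeros in $\C^*$, counted with multiplicity. The integer $g$ is the \emph{spectral genus}.
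\end{definition}

We check that $g$ is well defined in Proposition \ref{prop-ft}. It is zero exactly when the metric is flat. By Pinkall--Sterling \cite{PS} and Hitchin \cite{H}, the universal cover of every minimal torus in $S^3$ is of finite type. We have the following existence result.

\begin{theorem}\label{exist}
Suppose that $ds^2$ is of finite type with spectral genus $g$. For $|\lambda|=1$, there are real symmetric $4\times4$ matrices $E(\lambda)$, with two double eigenvalues $\pm e(\lambda)$, $e(\lambda)>0$, which have the following property. Let $\lambda_1,\dots,\lambda_m$ have distinct squares, and let the real numbers $t_j>0$ and $s_j$ satisfy
\begin{equation}\label{moments}
|s_j|\,e(\lambda_j)\le t_j,\qquad \sum_{j=1}^mt_j=1,\qquad
\sum_{j=1}^ms_j\lambda_j^{2k-g-1}=0\quad(0\le k\le g+1).
\end{equation}
Then \eqref{form} with $H_j=t_jI+s_jE(\lambda_j)$ is an isometric minimal immersion into a unit sphere. For every odd $n\ge2g+5$, these include full immersions into $S^n$ that are not Lawson sums.
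\end{theorem}

Here is an example, which we verify directly in Proposition \ref{prop-ex}. Lawson's minimal torus $(\cos x\,e^{3iy},\sin x\,e^{4iy})$ in $S^3$ has the metric $dx^2+G\,dy^2$, where $G=9+7\sin^2x$. Let $\theta(x)$ be a primitive of $24\sqrt5/((24-G)\sqrt G)$. Then
\begin{equation}\label{example}
f=\frac1{\sqrt{135}}\Big(\sqrt{5G}\,e^{5iy},\ \sqrt7\sin x\,e^{4iy},\ \sqrt{72-3G}\,e^{i(y+\theta)},\ \sqrt{72-3G}\,e^{i(y-\theta)}\Big)
\end{equation}
is a complete minimal cylinder in $S^7\subset\C^4$ with the same metric, and it violates Conjecture \ref{conj}.

Next we show that Theorem \ref{exist} accounts for every exception.

\begin{theorem}\label{classify}
If $ds^2$ is not of finite type, then every isometric minimal immersion $M\to S^n$ is a Lawson sum. If $ds^2$ is of finite type with spectral genus $g$, then every such immersion is congruent to one given by \eqref{moments}. In this case, a full immersion into $S^n$ that is not a Lawson sum exists if and only if $n$ is odd and $n\ge 2g+5$.
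\end{theorem}

Thus Conjecture \ref{conj} is true for $n\le6$. There are no full immersions for even $n$, and the metric of \eqref{example} has full counterexamples for every odd $n\ge7$. For closed surfaces of higher genus, the conjecture holds in a global form.

\begin{theorem}\label{closed}
Let $f:\Sigma\to S^n$ be a minimal immersion of a connected surface whose metric satisfies \eqref{ricci}, with $K\not\equiv1$. Suppose that $\sup K=1$ or $\inf K=-\infty$. Then $f$ is congruent to $a_1F_1\oplus\cdots\oplus a_mF_m$, where $\sum a_j^2=1$ and the $F_j:\Sigma\to S^3$ are isometric minimal immersions. This applies to every closed minimal surface with $\chi(\Sigma)<0$ that satisfies \eqref{ricci}.
\end{theorem}

\section{Toda systems and ordinary differential equations}

In this section we attach to an immersion its harmonic sequence and the infinite Gram matrix of that sequence. The sequence, the equations for its inner products, and the holomorphicity of the first nonzero one are standard; see \cite{BW,BPW}. We include the short proofs. The new step is Proposition \ref{prop-per}, where positivity forces the Gram matrix to be periodic. Theorem \ref{necessary} is proved at the end of the section.

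We write $u\cdot v$ for the bilinear product on $\C^{n+1}$, and $\la u,v\ra=u\cdot\bar v$. A map $f:M\to\R^{n+1}$ is an isometric minimal immersion into $S^n$ if and only if
\begin{equation}\label{eig}
f_{z\bar z}+e^wf=0
\end{equation}
and $|f|=1$, $f_z\cdot f_z=0$. Indeed, $|f_z|^2=e^w$ then follows by applying $\p\pb$ to $|f|^2$.

For $a\in\Z$, define
\[
(h_0,h_1,h_2,h_3)=(1,e^w,1,e^{-w}),\quad h_{a+4}=h_a,\quad p_a=\p\log h_a,\quad \gamma_a=h_a/h_{a-1}.
\]
Note that $h_{-a}=1/h_a$. Equation \eqref{sinh} becomes the Toda system
\begin{equation}\label{toda}
\pb p_a=\gamma_{a+1}-\gamma_a .
\end{equation}
A \emph{chain} is a sequence $(\psi_a)_{a\in\Z}$ of scalar or vector valued functions with
\begin{equation}\label{chain}
\p\psi_a=\psi_{a+1}+p_a\psi_a,\qquad \pb\psi_a=-\gamma_a\psi_{a-1}.
\end{equation}

\begin{lemma}\label{lem-chain}
Every solution $f$ of \eqref{eig} is the term $\psi_0$ of a unique chain, and $\psi_4=\cL f$. If $f$ is real, then
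\begin{equation}\label{real}
\bar\psi_a=(-1)^ah_a\psi_{-a}.
\end{equation}
\end{lemma}

\begin{proof}
The first equation in \eqref{chain} defines $\psi_1,\psi_2,\dots$, and the second defines $\psi_{-1},\psi_{-2},\dots$. If both equations hold at the index $a$, then \eqref{toda} gives
\[
\pb\psi_{a+1}+\gamma_{a+1}\psi_a=-\gamma_a\big(\p\psi_{a-1}-\psi_a-p_{a-1}\psi_{a-1}\big).
\]
So the second equation at $a+1$ is equivalent to the first at $a-1$. The second equation at $1$ is \eqref{eig}, and induction in both directions gives all the others. If $f$ is real, substitution shows that $(-1)^ah_a\bar\psi_{-a}$ is also a chain with zeroth term $f$, and \eqref{real} follows from uniqueness.
\end{proof}

For $\mu\in\C^*$, let $V_\mu$ be the space of scalar chains with $\psi_{a+4}=\mu\psi_a$. We identify it with the space of solutions of \eqref{eig} with $\cL f=\mu f$. For such chains, \eqref{chain} is a closed first order system for $(\psi_0,\dots,\psi_3)$, so $\dim V_\mu\le4$.

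Let $\psi^\lambda_a$ be the chain of $f_\lambda$, and let $N$ be the unit normal of $f_\lambda$. The structure equations $\p^2f_\lambda=w_z\p f_\lambda+\lambda N$ and $\p N=-\lambda e^{-w}\pb f_\lambda$ give
\[
\psi^\lambda_1=\p f_\lambda,\qquad \psi^\lambda_2=\lambda N,\qquad
\psi^\lambda_3=-\lambda^2e^{-w}\pb f_\lambda,\qquad \psi^\lambda_4=\lambda^2f_\lambda .
\]
Hence $\psi^\lambda_{a+4}=\lambda^2\psi_a^\lambda$, and $\psi_0^\lambda,\dots,\psi_3^\lambda$ is an orthogonal basis of $\C^4$ with $|\psi^\lambda_a|^2=h_a$. It follows that the four coordinates of $f_\lambda$ form a basis of $V_{\lambda^2}$.

We now consider matrices $X=(X_{ab})_{a,b\in\Z}$ of smooth functions on $M$. The entries $X_{a,a+k}$ form the \emph{diagonal $k$}, and $X$ is \emph{periodic} if $X_{a+4,b+4}=X_{ab}$. Let $S$ be the shift $(S\psi)_a=\psi_{a+1}$, so that $S^k$ has ones on the diagonal $k$. Write \eqref{chain} as $\p\psi=\mathcal A\psi$, $\pb\psi=\mathcal B\psi$. We call $X$ a \emph{Killing matrix} if $\p X=[\mathcal A,X]$ and $\pb X=[\mathcal B,X]$, that is,
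\begin{align}
\p X_{ab}&=X_{a+1,b}-X_{a,b-1}+(p_a-p_b)X_{ab},\label{k1}\\
\pb X_{ab}&=\gamma_{b+1}X_{a,b+1}-\gamma_aX_{a-1,b}.\label{k2}
\end{align}
The matrices $S^{4k}$ are Killing. By \eqref{chain}, so is $\la\psi_a,\psi_b'\ra/h_b$ for any two chains $\psi,\psi'$. If $X$ is Killing, then so is its adjoint
\[
X^*_{ab}=(h_a/h_b)\,\overline{X_{ba}}.
\]

\begin{lemma}\label{lem-edge}
If the diagonal $k+1$ of a Killing matrix $X$ vanishes, then all the entries of the diagonal $k$ equal one holomorphic function $c$. If $X$ is also periodic, then $c$ is constant.
\end{lemma}

\begin{proof}
Equation \eqref{k1} with $b=a+k+1$ gives $X_{a+1,a+k+1}=X_{a,a+k}$, and \eqref{k2} with $b=a+k$ gives $\pb c=0$. If $X$ is periodic, sum \eqref{k1} with $b=a+k$ over $0\le a\le3$. The right side sums to zero, so $\p c=0$.
\end{proof}

The \emph{Gram matrix} of a solution $f$ of \eqref{eig} with chain $\psi$ is $\Gamma_{ab}=\la\psi_a,\psi_b\ra/h_b$. It is a self-adjoint Killing matrix.

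\begin{lemma}\label{lem-center}
A real solution $f$ of \eqref{eig} is an isometric minimal immersion into the unit sphere if and only if $\Gamma_{ab}=\delta_{ab}$ for $|a-b|\le2$.
\end{lemma}

\begin{proof}
The condition is sufficient because $\Gamma_{00}=|f|^2$ and $\Gamma_{1,-1}=-f_z\cdot f_z$.

Conversely, the self-adjoint Killing matrix $D=\Gamma-I$ satisfies $D_{00}=D_{10}=0$. If $D_{aa}=0$, then \eqref{k1} at $(a,a)$ gives $D_{a+1,a}=D_{a,a-1}$. If $D_{a+1,a}=0$, then $D_{a,a+1}=0$, and \eqref{k1} at $(a,a+1)$ gives $D_{a+1,a+1}=D_{aa}$. By induction in both directions, the diagonals $0$ and $\pm1$ of $D$ vanish. By Lemma \ref{lem-edge}, all the entries of the diagonal $-2$ equal $D_{1,-1}=0$. The diagonal $2$ vanishes by self-adjointness.
\end{proof}

\begin{proposition}\label{prop-per}
The Gram matrix of an isometric minimal immersion $M\to S^n$ is periodic.
\end{proposition}

\begin{proof}
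The coefficients in \eqref{k1} and \eqref{k2} have period four, so $D_{ab}=\Gamma_{a+4,b+4}-\Gamma_{ab}$ is a self-adjoint Killing matrix. Its diagonal $0$ vanishes by Lemma \ref{lem-center}. Suppose that its diagonal $k+1$ vanishes. By Lemma \ref{lem-edge}, $D_{a,a+k}=c$ is independent of $a$, so
\[
\Gamma_{4l,\,4l+k}=\Gamma_{0k}+lc\qquad\text{for all }l\in\Z.
\]
But $|\psi_a|^2=h_a$ by Lemma \ref{lem-center}, and the Cauchy--Schwarz inequality bounds the left side by $h_k^{-1/2}$. Letting $l\to\infty$ at each point of $M$, we get $c=0$. Hence all the diagonals $k\le0$ of $D$ vanish, and $D=0$ by self-adjointness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{necessary}]
The functions $w$ and $f$ are real analytic by elliptic regularity. Fix $x_0\in M$. By \eqref{chain}, every derivative of $f$ at $x_0$ is a combination of the vectors $\psi_a(x_0)$. Since $f$ is full, these vectors span $\C^{n+1}$. By Proposition \ref{prop-per}, there is a unitary $U$ with $U\psi_a(x_0)=\psi_{a+4}(x_0)$ for all $a$. All the terms of the chain $\psi_{a+4}-U\psi_a$ vanish at $x_0$, and so do all their derivatives, again by \eqref{chain}. Therefore $\psi_{a+4}=U\psi_a$ on $M$, and in particular $\cL f=Uf$.

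By \eqref{real}, $\bar Uf=\bar\psi_4=\psi_{-4}=U^{-1}f$, so $\bar U=U^{-1}$. Hence $Uv=\mu v$ implies $U\bar v=\mu\bar v$. Thus the eigenspaces of $U$ are the complexifications of mutually orthogonal subspaces of $\R^{n+1}$. Write the distinct eigenvalues as $\lambda_1^2,\dots,\lambda_m^2$. The projection of $f$ to the $j$th subspace has coordinates in $V_{\lambda_j^2}$, so it equals $C_jf_{\lambda_j}$ for a real matrix $C_j$. This gives \eqref{form} with $H_j=C_j^tC_j$.

The spaces $V_\mu$ lie in different eigenspaces of $\cL$. So the coordinates of maps $f_\lambda$ with distinct $\lambda^2$ are linearly independent. This gives $n+1=\sum\rank H_j$. It also shows that the function
\[
f(x)\cdot f(x')=\sum_jH_jf_{\lambda_j}(x)\cdot f_{\lambda_j}(x')
\]
on $M\times M$ determines the pairs $(\lambda_j^2,H_j)$.
\end{proof}

\section{Existence of immersions}

In this section we prove Theorem \ref{exist}. The matrices $E(\lambda)$ come from one Killing matrix with finitely many nonzero diagonals. We show in Proposition \ref{prop-S} that it is essentially unique, and in Proposition \ref{prop-ft} that it exists exactly for metrics of finite type. The use of linear relations among squared eigenfunctions of a finite-gap operator to produce harmonic maps into spheres appears in the work of Krichever \cite{Kr}.

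A periodic matrix $X$ with finitely many nonzero diagonals acts on the sequences with $v_{a+4}=\mu v_a$. In the coordinates $v_0,\dots,v_3$, it acts by
\[
X(\mu)_{ab}=\sum_kX_{a,b+4k}\,\mu^k,\qquad 0\le a,b\le3.
\]
This identifies such matrices with $4\times4$ matrices of Laurent polynomials in $\mu$, and it identifies $S^4$ with $\mu$. Let $\cK$ be the algebra of those which are Killing. For $X\in\cK$, the Laurent polynomial $\tr X(\mu)$ is constant on $M$, since its derivatives are traces of commutators.

Define the transpose of a matrix by
\[
X^\dagger_{ab}=(-1)^{a+b}X_{-b,-a}.
\]
This operation reverses products, preserves each diagonal, and commutes with $*$. It preserves Killing matrices because $\mathcal A^\dagger=-\mathcal A$ and $\mathcal B^\dagger=-\mathcal B$. The matrix $X^\dagger(\mu)$ is the adjoint of $X(\mu)$ for the symmetric form $\sum_{a=0}^3(-1)^av_av'_{-a}$, whose quadratic form is
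\begin{equation}\label{quad}
v_0^2+\mu^{-1}(v_2^2-2v_1v_3).
\end{equation}
We call a periodic matrix \emph{traceless} if $\sum_{a=0}^3X_{a,a+4k}=0$ for every $k$, and we put
\[
\cS=\{X\in\cK:\ X^\dagger=X,\ X\text{ is traceless}\}.
\]
This is a $\C[\mu^{\pm1}]$-module, and it is stable under $*$. For $0\ne X\in\cK$, the \emph{top} and \emph{bottom indices} are the largest and smallest $k$ for which the diagonal $k$ is nonzero. Their difference is the \emph{width} of $X$.

\begin{proposition}\label{prop-S}
\begin{enumerate}
\item The algebra $\cK$ has no zero divisors, and the top and bottom indices add under multiplication.
\item The top and bottom indices of a nonzero element of $\cS$ are $\equiv2\pmod4$.
\item If $\cS\ne0$, then $\cS=\C[\mu^{\pm1}]X_0$, where $X_0(\mu)\ne0$ for all $\mu\in\C^*$. Moreover, $X_0^2=\beta(\mu)I$ for a nonzero Laurent polynomial $\beta$.
\end{enumerate}
\end{proposition}

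\begin{proof}
By Lemma \ref{lem-edge}, all the entries of the top diagonal of a nonzero $X\in\cK$ equal one constant $c\ne0$. This proves (1) for the top index $k$. If $X\in\cS$, then $X^\dagger=X$ gives $c=(-1)^kc$, and tracelessness excludes $k\equiv0\pmod 4$. This proves (2) for the top index. For the bottom index, apply these facts to $X^*$.

Let $X,Y\in\cS$ be nonzero. The top diagonal of $XY$ is a nonzero constant and has index divisible by $4$, so $\tr XY\ne0$. The element $Y'=\tr(X^2)Y-\tr(XY)X$ of $\cS$ has $\tr XY'=0$, and therefore $Y'=0$. Thus any two nonzero elements of $\cS$ are proportional over $\C(\mu)$.

Choose $X_0\in\cS\setminus\{0\}$ of least width. If $X_0(\mu_0)$ vanishes at one point of $M$, then it vanishes everywhere by the Killing equations, and $X_0/(\mu-\mu_0)\in\cS$ has smaller width. So $X_0$ has no zeros. If $Y=qX_0\in\cS$ with $q$ rational, it follows that $q$ has no poles in $\C^*$. Hence $X_0$ generates $\cS$.

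The traceless part of $X_0^2$ lies in $\cS$, so $X_0^2=qX_0+\beta I$ with $q,\beta\in\C[\mu^{\pm1}]$. The polynomial $t^2-qt-\beta$ is irreducible over $\C(\mu)$, since $X_0$ is not scalar and $\cK$ has no zero divisors. So its square is the characteristic polynomial of $X_0(\mu)$, and $2q=\tr X_0=0$. Finally, $\beta\neq0$ by (1).
\end{proof}

\begin{proposition}\label{prop-ft}
The metric is of finite type if and only if $\cS\ne0$. In that case the spectral genus $g$ is well defined and $X_0$ has width $4g$. Moreover, $g=0$ if and only if the metric is flat.
\end{proposition}

\begin{proof}
Put $\mu=-4\nu^2$, and define an isomorphism $T_\nu:\C^2\otimes\C^2\to\C^4$ by
\[
T_\nu(\varphi\otimes\chi)=\big(\varphi_0\chi_1-\varphi_1\chi_0,\ -2\nu\varphi_0\chi_0,\ -2\nu(\varphi_0\chi_1+\varphi_1\chi_0),\ -4\nu\varphi_1\chi_1\big).
\]
Let $\varphi$ and $\chi$ solve \eqref{lax} with the parameters $\nu$ and $-\nu$, and call these four components $\psi_0,\dots,\psi_3$. Differentiation gives
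\[
\p\psi_0=\psi_1,\quad(\p-w_z)\psi_1=\psi_2,\quad\p\psi_2=\psi_3,\quad(\p+w_z)\psi_3=\mu\psi_0,\quad\pb\psi_1=-e^w\psi_0.
\]
By Lemma \ref{lem-chain}, $T_\nu$ therefore identifies the system defining $V_\mu$ with the tensor product of the systems \eqref{lax} for $\nu$ and $-\nu$. The form \eqref{quad} vanishes on decomposable tensors, so it is a multiple of the determinant on $\C^2\otimes\C^2$. Hence its special orthogonal group consists of the maps $g_1\otimes g_2$ with $g_i\in SL_2(\C)$, and its traceless self-adjoint maps form $\sltwo\otimes\sltwo$.

Suppose that $\xi$ is as in Definition \ref{ft} and has no zeros. Put
\[
X=T_\nu\big(\xi(\nu)\otimes\xi(-\nu)\big)T_\nu^{-1}.
\]
Since $T_{-\nu}(\chi\otimes\varphi)=-T_\nu(\varphi\otimes\chi)$, this Laurent polynomial is even in $\nu$, and so $X\in\cS$. It has no zeros, so it equals $c\mu^lX_0$. If $\det\xi$ has $d$ zeros in $\C^*$, then the nonzero scalar $X^2=\det\xi(\nu)\det\xi(-\nu)$ has $d$ zeros as a function of $\mu$. Thus $X^2$ has width $4d$, and $X_0$ has width $2d$. By Proposition \ref{prop-S}(2), $d=2g$ is even, and it does not depend on $\xi$.

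Conversely, suppose that $\cS\ne0$, and regard $X_0$ as a map to $\sltwo\otimes\sltwo$. When $\beta(\mu)\ne0$, the map $X_0/\sqrt\beta$ is a self-adjoint involution of trace zero. So it is special orthogonal, and hence it is a decomposable tensor. At a fixed point $x_0$, the tensor $X_0$ therefore has rank one over the principal ideal domain $\C[\nu^{\pm1}]$. We can then write it as $v\otimes v'$, where $v,v'$ are Laurent polynomials with values in $\sltwo$ and $\det v\det v'=\beta\ne0$.

Extend $v$ and $v'$ to solutions $\xi$ and $\xi'$ of the commutator equations of Definition \ref{ft}, with the parameters $\nu$ and $-\nu$. They are holomorphic in $\nu\in\C^*$, and $X_0=\xi\otimes\xi'$ on $M$. For every linear form $\ell$ on $\sltwo$,
\[
\ell(\xi)^2\det v'=\det\big((\ell\otimes1)X_0\big).
\]
Hence $\ell(\xi)$ has at most poles at $\nu=0$ and $\nu=\infty$, of orders bounded on $M$. So $\xi$ is a nonzero Laurent polynomial, and the metric is of finite type.

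Finally, $g=0$ means that $S^2$ is a Killing matrix. By \eqref{k1}, this forces $w_z=0$, and hence $w=0$ by \eqref{sinh}. Conversely, $S^2$ is Killing when $w=0$.
\end{proof}

For a constant $4\times4$ matrix $H$ and $|\lambda|=1$, put
\[
\Gamma(H,\lambda)_{ab}=\la H\psi_a^\lambda,\psi_b^\lambda\ra/h_b=(-1)^b\,H\psi^\lambda_a\cdot\psi^\lambda_{-b}.
\]
This is a periodic Killing matrix which determines $H$. It is traceless if $H$ is, and
\begin{equation}\label{Gprop}
S^4\,\Gamma(H,\lambda)=\lambda^2\,\Gamma(H,\lambda),\quad
\Gamma(H,\lambda)^*=\Gamma(\bar H^t,\lambda),\quad
\Gamma(H,\lambda)^\dagger=\Gamma(H^t,\lambda).
\end{equation}
The Gram matrix of \eqref{form} is $\sum_j\Gamma(H_j,\lambda_j)$.

Each $X\in\cK$ maps $V_{\lambda^2}$ to itself. So there is a constant matrix $X[\lambda]$ with $\sum_bX_{ab}\psi_b^\lambda=X[\lambda]\psi_a^\lambda$, and it is similar to $X(\lambda^2)^t$. Taking inner products with the $\psi^\lambda_b$ gives
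\begin{equation}\label{delta}
\Gamma(X[\lambda],\lambda)=\sum_{k\in\Z}\lambda^{2k}S^{-4k}X,
\end{equation}
where the sum is finite in each entry. By \eqref{Gprop}, $X^*[\lambda]$ is the conjugate transpose of $X[\lambda]$, and $X^\dagger[\lambda]$ is its transpose.

\begin{proof}[Proof of Theorem \ref{exist}]
Multiply $X_0$ by a power of $\mu$ so that its bottom and top indices are $2$ and $4g+2$. Comparing indices, we get $X_0^*=c\mu^{-g-1}X_0$ for a constant $c$, and $|c|=1$ because $*$ is an involution. After multiplying $X_0$ by a constant, we have $c=1$. We keep this normalization for the rest of the paper, and we define
\begin{equation}\label{defE}
E(\lambda)=\lambda^{-g-1}X_0[\lambda].
\end{equation}
This matrix is Hermitian and symmetric, and hence real. It is nonzero and traceless, and its square is scalar. So it has two double eigenvalues $\pm e(\lambda)$, with $e(\lambda)=|\beta(\lambda^2)|^{1/2}>0$.

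Assume \eqref{moments}. Then the $H_j$ are positive semidefinite. By \eqref{delta}, the Gram matrix of \eqref{form} is
\[
\sum_jt_j\,\Gamma(I,\lambda_j)+\sum_{k\in\Z}\Big(\sum_js_j\lambda_j^{2k-g-1}\Big)S^{-4k}X_0 .
\]
The first sum agrees with the identity on the diagonals $-2,\dots,2$. In the second sum, the terms with $0\le k\le g+1$ vanish. The terms with $k\le-1$ lie on the diagonals $\ge6$, and those with $k\ge g+2$ lie on the diagonals $\le-6$. By Lemma \ref{lem-center}, \eqref{form} is an isometric minimal immersion into the unit sphere.

Now let $n=2m-1\ge2g+5$, and choose any $\lambda_1,\dots,\lambda_m$ with distinct squares. The $g+2$ linear equations for the $s_j$ in \eqref{moments} are permuted by complex conjugation. Any $g+2$ columns of their matrix are independent, by the Vandermonde determinant. Since $m\ge g+3$, for each $j$ there is a real solution with $s_j\ne0$. So a generic real solution has all $s_j\ne0$. Put $t_j=|s_j|e(\lambda_j)$, and scale so that $\sum t_j=1$. Then every $H_j$ has rank two. By Theorem \ref{necessary}, the immersion is full in $S^{2m-1}$ and is not a Lawson sum.
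\end{proof}

The next computation does not use the preceding results of this section. It is a case of Hermite's formula for the product of two solutions of the Lam\'e equation.

\begin{proposition}\label{prop-ex}
The map \eqref{example} is an isometric minimal immersion of $(\R^2,dx^2+G\,dy^2)$ into $S^7$, and it is not a Lawson sum.
\end{proposition}

\begin{proof}
The metric is that of a minimal surface in $S^3$, and $K=1-144/G^2<1$. Put $D=\sqrt G\,\p_x$ and $\Pi(t)=t(t-9)(t-16)$. Then
\[
\Delta=G^{-1}(D^2+\p_y^2),\qquad (DG)^2=-4\Pi(G),\qquad D^2G=-2\Pi'(G).
\]
Let $k=5$ or $k=1$, and put $\tau=25-k^2$, $R=|G-\tau|$ and $D\vartheta=\pm\sqrt{\Pi(\tau)}/R$. The function $u=\sqrt R\,e^{i(\vartheta(x)+ky)}$ satisfies $\Delta u=-2u$ if and only if
\[
2RD^2R-(DR)^2+4(2G-k^2)R^2=4\Pi(\tau).
\]
This identity is Taylor's formula
\[
\Pi(\tau)=\Pi(G)+(\tau-G)\Pi'(G)+(\tau-G)^2(2G+\tau-25).
\]
Since $\Pi(0)=0$ and $\Pi(24)=(24\sqrt5)^2$, this treats three components of $f$. The remaining one is a coordinate of Lawson's torus. So $\Delta f=-2f$. Moreover,
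\begin{align*}
135|f|^2&=5G+(G-9)+2(72-3G)=135,\\
135|f_y|^2&=125G+16(G-9)+2(72-3G)=135G.
\end{align*}
The vectors $f_x$ and $f_y$ are orthogonal in $\R^8$, because the terms with $\pm\theta'$ cancel. Finally, $\Delta|f|^2=0$ gives $|f_x|^2+|f_y|^2/G=2$, so $|f_x|=1$.

The coordinates of a Lawson sum span a direct sum of spaces $V_\mu$. If this span contains $\sin x\cos4y$, then it contains the whole space $V_\mu$ of Lawson's torus, including $\cos x\cos3y$. But the frequency $3$ does not occur in \eqref{example}.
\end{proof}

\section{Classification by Killing matrices}

In this section we prove Theorems \ref{classify} and \ref{closed}. The traceless part of the Gram matrix of an immersion vanishes near the main diagonal, so it splits into two Killing matrices. From either of them we obtain an element of $\cS$ which records the traceless parts of all the $H_j$.

\begin{proposition}\label{prop-cut}
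Suppose that \eqref{form} is an isometric minimal immersion into the unit sphere. Write $H_j=t_jI+H_j^0$ with $\tr H_j^0=0$, and put $\mu_j=\lambda_j^2$ and $P(\mu)=\prod_j(\mu-\mu_j)$. Then $\sum t_j=1$, and there is an $X\in\cS$, supported on the diagonals $6\le k\le 4m-6$, such that
\begin{equation}\label{res}
X[\lambda_j]=\mu_jP'(\mu_j)\,H_j^0,\qquad 1\le j\le m.
\end{equation}
\end{proposition}

\begin{proof}
Let $\Gamma_j=\Gamma(H_j^0,\lambda_j)$ and $\Gamma^0=\sum_j\Gamma_j$. By Lemma \ref{lem-center}, $\Gamma^0$ agrees with $(1-\sum t_j)I$ on the diagonals $-2,\dots,2$. Since $\Gamma^0$ is traceless, we have $\sum t_j=1$, and these diagonals vanish. Write $\Gamma^0=\Gamma^-+\Gamma^+$, where $\Gamma^-$ lies on the diagonals $\le-3$ and $\Gamma^+$ lies on the diagonals $\ge3$. Each of the equations \eqref{k1} and \eqref{k2} involves only two adjacent diagonals, so $\Gamma^-$ and $\Gamma^+$ are Killing. They are also periodic, traceless and fixed by $\dagger$.

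By \eqref{Gprop}, $P(S^4)\Gamma^0=0$. Define
\[
X=P(S^4)\,\Gamma^-=-P(S^4)\,\Gamma^+.
\]
The first expression lies on the diagonals $\le4m-3$, and the second on the diagonals $\ge3$. Hence $X\in\cS$. By Proposition \ref{prop-S}(2), it is supported on $6\le k\le4m-6$.

Let $Y_j$ be the part of $\Gamma_j$ on the diagonals $0,1,2,3$. By \eqref{Gprop},
\[
\Gamma_j=\sum_{k\in\Z}\mu_j^kS^{-4k}Y_j,\qquad
\Gamma^-=\sum_j\sum_{k\ge1}\mu_j^kS^{-4k}Y_j .
\]
Since $(S^4-\mu_j)\sum_{k\ge1}\mu_j^kS^{-4k}Y_j=\mu_jY_j$, we obtain
\[
X=\sum_j\mu_j\prod_{i\ne j}(S^4-\mu_i)\,Y_j .
\]
Substitute this in \eqref{delta} with $\lambda=\lambda_j$. Under the sum over $k$, the factor $S^4$ can be replaced by $\mu_j$. So $\Gamma(X[\lambda_j],\lambda_j)=\mu_jP'(\mu_j)\Gamma_j$, which is \eqref{res}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classify}]
We may assume that the immersion is full. By Theorem \ref{necessary}, it has the form \eqref{form}, and $t_j=\frac14\tr H_j>0$. Let $X$ be given by Proposition \ref{prop-cut}. If the metric is not of finite type, then $X=0$ by Proposition \ref{prop-ft}. By \eqref{res}, all the $H_j$ are scalar, and the immersion is a Lawson sum.

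Suppose that the metric is of finite type. Then $X$ is a multiple of $X_0$ by a Laurent polynomial. Since the bottom and top indices of $X_0$ are $2$ and $4g+2$, we have
\[
X=\mu\,r(\mu)X_0,\qquad r\in\C[\mu],\quad\deg r\le m-g-3,
\]
where $r=0$ if $m<g+3$. By \eqref{res} and \eqref{defE},
\[
H_j^0=s_jE(\lambda_j),\qquad s_j=\lambda_j^{g+1}\,\frac{r(\mu_j)}{P'(\mu_j)} .
\]
The $s_j$ are real because $H_j^0$ and $E(\lambda_j)\ne0$ are real. Since $H_j$ is positive semidefinite, $|s_j|e(\lambda_j)\le t_j$. For $0\le k\le g+1$, the polynomial $\mu^kr$ has degree at most $m-2$, so
\[
\sum_js_j\lambda_j^{2k-g-1}=\sum_j\operatorname*{Res}_{\mu=\mu_j}\frac{\mu^kr(\mu)}{P(\mu)}=0 .
\]
Thus \eqref{moments} holds.

Each $H_j$ has rank two or four, so $n$ is odd and $n+1\ge2m$. If the immersion is not a Lawson sum, then $r\ne0$. Hence $m\ge g+3$ and $n\ge2g+5$. All such $n$ occur by Theorem \ref{exist}.
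\end{proof}

In particular, the non-flat metric of Proposition \ref{prop-ex} has $g=1$, so it has full counterexamples in every odd dimension $n\ge7$.

The next lemma is a form of the familiar fact that surfaces of finite type have no umbilics.

\begin{lemma}\label{lem-bound}
If the metric is of finite type, then $w$ is bounded on $M$.
\end{lemma}

\begin{proof}
Let $C=\max_{|\lambda|=1}e(\lambda)$. By \eqref{delta} and the Cauchy--Schwarz inequality,
\[
\Big|\sum_k(X_0)_{a,b+4k}\,\mu^k\Big|\le C\,(h_a/h_b)^{1/2}\qquad\text{for }|\mu|=1.
\]
Averaging over $\mu$ gives the same bound for $|(X_0)_{ab}|$. For $b=a+4g+2$, this entry is a constant $c\ne0$. Taking $a=1$ and $a=3$, we get $|c|\le Ce^{w}$ and $|c|\le Ce^{-w}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
We may assume that $f$ is full. By the Codazzi equation, the $(2,0)$ part of the second fundamental form is locally a holomorphic section. By the Gauss equation, it vanishes exactly where $K=1$. So this set is discrete, and $\Sigma_*=\{K<1\}$ is connected and dense. Let $M$ be the universal cover of $\Sigma_*$. By hypothesis, $w=-\frac12\log(1-K)$ is unbounded on $M$. By Lemma \ref{lem-bound} and Theorem \ref{classify}, the lift of $f$ to $M$ is a Lawson sum.

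Hence $\R^{n+1}$ is an orthogonal sum of four-dimensional subspaces, with projections $\pi_j$, such that $\pi_jf$ lifts to a map congruent to $a_jf_{\lambda_j}$ with $a_j>0$. The maps $F_j=a_j^{-1}\pi_jf$ are smooth on all of $\Sigma$. They are isometric minimal immersions into $S^3$ on $\Sigma_*$, and hence on $\Sigma$ by continuity.

Finally, let $\Sigma$ be closed with $\chi(\Sigma)<0$. Then $K\not\equiv1$ by the Gauss--Bonnet theorem. If $K<1$ everywhere, then $(1-K)^{1/2}ds^2$ is a flat metric on $\Sigma$, which is impossible. So $\sup K=1$.
\end{proof}

\begin{remark}
Ramanathan \cite{R} proved that a closed oriented minimal surface in $S^3$ has only finitely many noncongruent isometric minimal immersions into $S^3$. If its genus is at least two, then Theorems \ref{necessary} and \ref{closed} show that the congruence classes of its isometric minimal immersions into spheres of all dimensions form a finite-dimensional simplex, with barycentric coordinates $a_j^2$.

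For a minimal torus in $S^3$, Theorem \ref{classify} lists all the isometric minimal immersions of the universal cover. We do not decide whether one that is neither flat nor a Lawson sum can be doubly periodic.
\end{remark}

\end{document}
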